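# The Free Energy of Generalized Approximate Message Passing Is Exact for Arbitrary Priors, Output Channels and Variance Profiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sum-product generalized approximate message passing (GAMP) estimates a random vector that is observed through a linear transform and a componentwise output channel. Its fixed points are known to be critical points of a certain free energy. This function is non-convex and is not derived as a bound, so its relation to the true posterior has remained unclear. We show that its global minimum equals the negative log evidence to leading order. The result holds for matrices with independent zero-mean sub-Gaussian entries and an arbitrary bounded variance profile, for nonlinear channels that need not be log-concave, and for every bounded prior, with arbitrary dependence among the components. There is no restriction on the noise level or the sampling ratio. When the components are independent, we also prove the replica formula for an arbitrary variance profile. We further show that, given a vanishing amount of side information, every global minimizer recovers the posterior marginals in total variation.

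## I. Introduction

Consider a random vector $\mathbf x\in[-1,1]^n$ with prior $P$, a known matrix $\mathbf A\in\mathbb R^{m\times n}$, and measurements $y_i$ drawn independently from densities $p_i(y_i|z_i)$, where $\mathbf z=\mathbf A\mathbf x$. The posterior is

$$
p(d\mathbf x|\mathbf y)=\frac1Z\prod_{i=1}^m p_i\big(y_i|(\mathbf A\mathbf x)_i\big)\,P(d\mathbf x), \tag{1}
$$

and the normalization $Z$ is the *evidence*. This model includes generalized linear regression, quantized compressed sensing and phase retrieval. The aim of inference is to compute $\log Z$ and the marginals of (1).

Sum-product GAMP [1] is a standard approximate method for this task. Rangan, Schniter, Riegler, Fletcher and Cevher [2] showed that its fixed points are critical points of the *large system limit Bethe free energy* (LSL-BFE). Later work developed damped and double-loop methods for finding such points [3], [4]. These results do not say whether the LSL-BFE is the right function to minimize. It may have many critical points, and its global minimum could be an artifact of the approximation. State evolution [5] does not decide the matter, since it follows a single trajectory, and in the "hard phase" that trajectory is not Bayes optimal [6].

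The question has been studied for additive white Gaussian noise (AWGN) and i.i.d. Gaussian $\mathbf A$, where the LSL-BFE is the Thouless–Anderson–Palmer (TAP) free energy. Its exactness was predicted in [7] and is stated as a conjecture in [8], [9]. For the uniform prior on a sphere, the formula was proved at high noise by Qiu and Sen [8] and at all noise levels by Yu and Liu [10]; see also [11]. For i.i.d. priors, Celentano, Fan, Lin and Mei [9] constructed a *local* minimizer that gives the evidence and the marginals. They showed that it is global at high noise or small sampling ratio, where the function is convex. A related result for $\mathbb Z_2$ synchronization at strong signal is in [12]. We know of no corresponding result for general nonlinear channels, non-constant variance profiles or general dependent priors.

This paper treats all three at once. Our first result (Theorem 1) shows that the global minimum of the LSL-BFE is $-\log Z+o(n)$ for any matrix with independent entries and any prior. For priors with independent components, Theorem 2 evaluates this minimum. It extends the replica formula of [6] to arbitrary variance profiles and to priors and channels that vary with the index. Theorem 3 shows that the global minimizers give the posterior marginals, once a vanishing amount of side information is added to break symmetries.

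The proofs use several earlier ideas. Gordon's inequality [13] was applied to the TAP free energy in [9], and its exponential form is familiar from the work of Stojnic [14]. Bounding a partition function through many nearly orthogonal replicas is due to Subag [15] and to Chen, Panchenko and Subag [16], and was used for regression in [8]. Related results for spin glasses are [17], [18]. We also use pinning [19], [20], the Lindeberg method [21], and an interpolation of the type in [22], [6]. The main new step is a sharp bound on the *exponential moment* of the minimum of the LSL-BFE. For nonlinear channels it rests on a log-concavity property of permutation orbits.

## II. Review of GAMP and Its Free Energy

### A. Generalized Approximate Message Passing

For a probability measure $b$ on $[-1,1]^n$, called a *belief*, let $\hat{\mathbf x}$ and $\mathbf v$ be its vectors of means and variances. Products, quotients and squares of vectors are componentwise. Let $S_{ij}=A_{ij}^2$. The fixed-point equations of sum-product GAMP are

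$$
\boldsymbol\tau_p=\mathbf S\mathbf v,\quad \mathbf p=\mathbf A\hat{\mathbf x}-\mathbf s\,\boldsymbol\tau_p,\quad \mathbf s=\frac{\hat{\mathbf z}-\mathbf p}{\boldsymbol\tau_p},\quad \boldsymbol\tau_s=\frac{\mathbf 1-\boldsymbol\tau_z/\boldsymbol\tau_p}{\boldsymbol\tau_p}, \tag{2}
$$

$$
b(d\mathbf x)\propto P(d\mathbf x)\exp\Big[\mathbf s^T\mathbf A\mathbf x-\frac12\sum_j(\mathbf S^T\boldsymbol\tau_s)_j(x_j-\hat x_j)^2\Big]. \tag{3}
$$

Here $\hat z_i$ and $\tau_{z_i}$ are the mean and variance of the likelihood $p_i(y_i|z)$ multiplied by the Gaussian density with mean $(\mathbf p)_i$ and variance $\tau_{p_i}$, after normalization. If $P$ is a product measure, (3) is the usual scalar input step. Otherwise it is the exact Bayesian denoiser for $P$, which turbo methods such as [23] approximate.

### B. The Large System Limit Bethe Free Energy

The LSL-BFE of [2] depends on $b$ and on output beliefs with means $\mathbf A\hat{\mathbf x}$. Write $u_i(y,z)=\log p_i(y|z)$. Minimizing over the output beliefs leaves

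$$
J(b)=D(b\|P)-\sum_{i=1}^m\phi_{u_i(y_i,\cdot)}\big((\mathbf A\hat{\mathbf x})_i,(\mathbf S\mathbf v)_i\big), \tag{4}
$$

$$
\phi_u(\mu,\tau)=\sup_{\nu:\ \int t\,\nu(dt)=0}\Big\{\int u(\mu+\sqrt\tau\,t)\,\nu(dt)-D\big(\nu\|\mathcal N(0,1)\big)\Big\}. \tag{5}
$$

We minimize $J$ over all beliefs. If $P$ is a product measure, then so is every minimizer, and the problem is that of [2]. For AWGN of variance $\sigma^2$, (5) equals $-(y-\mu)^2/(2\sigma^2)-\frac12\log(2\pi(\sigma^2+\tau))$, which gives the TAP free energy of [7], [9].

### C. Model Assumptions

Let $dy$ be Lebesgue measure on $\mathbb R$ or counting measure on a subset of $\mathbb Z$. The prior, the channels and the law of $\mathbf A$ may all depend on $n$.

**Assumption 1.** The data are generated from the model, and $\mathbf A$ is independent of $\mathbf x$. There is a constant $L\ge1$ such that:

(a) $m\le Ln$.

(b) The entries of $\mathbf A$ are independent with mean zero, and $\mathbb E\exp(nA_{ij}^2/L)\le2$.

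(c) For all $i,y,z,z'$, we have $u_i(y,z)\le L$, $u_i(y,0)\ge-L(1+y^2)$, and
$$
|u_i(y,z)-u_i(y,z')|\le L(1+|y|+|z|+|z'|)|z-z'|,\qquad \int e^{|y|/L}p_i(y|z)\,dy\le Le^{L|z|}.
$$

The *variance profile* $\bar{\mathbf S}=\mathbb E\,\mathbf S$ has entries in $[0,L/n]$ and is otherwise arbitrary. It may, for example, be spatially coupled [24]. Condition (c) covers logistic and probit regression, noisy quantizers, and any Lipschitz function of $z$ observed in Gaussian noise, such as $|z|$. It excludes noiseless channels.

The following converse to the result of [2] connects minimizers with the algorithm.

**Lemma 1.** *Under Assumption 1(c), $J$ attains its minimum, and every minimizer with $\mathbf S\mathbf v>0$ satisfies (2)–(3). The condition $\mathbf S\mathbf v>0$ is automatic if each $u_i(y_i,\cdot)$ has a bounded second derivative and $\sum_jA_{ij}^2\operatorname{var}_P(x_j)>0$ for each $i$.*

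*Proof:* See Appendix A.

## III. The Global Minimum of the Free Energy

Our first result places no condition on the prior beyond its bounded support.

**Theorem 1.** *Under Assumption 1,*

$$
\frac1n\Big|\min_bJ(b)+\log Z\Big|\to0\quad\text{in probability.} \tag{6}
$$

*Moreover, let $J'$ be the LSL-BFE of any other prior and channels that satisfy Assumption 1(c) with the same measure $dy$, evaluated on the same data. Then, for every $\epsilon>0$, $\min J'\ge-\log Z-\epsilon n$ with probability tending to one.*

*Proof:* See Appendices B and C.

Thus $-J(b)$ is an asymptotic lower bound on the log evidence for all beliefs simultaneously, and the bound is tight. Under the conditions of Lemma 1, the GAMP fixed point of least free energy computes the evidence, including in the hard phase. The second statement shows that no wrong model attains a significantly smaller free energy than the true one. Since $P$ is arbitrary, the theorem also provides an exact free energy for GAMP with Markov, coded or generative priors. A free energy interpretation of turbo-type extensions was one of the questions raised in [2].

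The reason for the lower bound on $J$ is as follows. The evidence is a probability density in $\mathbf y$. We show that $e^{-\min J}$ behaves in the same way: after a truncation, its integral over $\mathbf y$, averaged over $\mathbf A$, is at most $e^{o(n)}$. Markov's inequality then prevents it from exceeding the true density $Z$ by an exponential factor. This argument does not require the value of $Z$.

## IV. Priors with Independent Components

In this section $P=\prod_jP_j$. The letters $G,G'$ denote independent standard Gaussian variables.

### A. The Replica Formula

Let $\boldsymbol\rho=\bar{\mathbf S}\,\mathbb E\mathbf x^2$. For $X\sim P_j$ and $r\geq 0$, define

$$
\zeta_j(\vartheta,r)=\int e^{\vartheta x-rx^2/2}P_j(dx),\qquad \psi_j(r)=\mathbb E\log\zeta_j(rX+\sqrt rG,r).
$$

Let $M_i(y,p,\tau)=\mathbb E\,p_i(y|p+\sqrt\tau G')$. For $0\le q\le\rho\le L$, define

$$
H_i(q,\rho)=\mathbb E\int(M_i\log M_i)(y,\sqrt qG,\rho-q)\,dy,\qquad \Psi_i(q)=H_i(q,\rho_i).
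$$

The functions $\psi_j$ and $\Psi_i$ are convex and nondecreasing, with bounded derivatives (Appendix A). For $\mathbf q\in\prod_i[0,\rho_i]$ and $h\ge0$, put

$$
\mathcal F_h(\mathbf q)=\sum_i\big[\Psi_i(q_i)-q_i\Psi_i'(q_i)\big]+\sum_j\psi_j(r_j+h),\qquad r_j=2\sum_i\bar S_{ij}\Psi_i'(q_i). \tag{7}
$$

Let $\mathcal F^*_h=\sup_{\mathbf q}\mathcal F_h(\mathbf q)$.

**Theorem 2.** *Under Assumption 1 with a product prior, $\frac1n\mathbb E|\log Z-\mathcal F_0^*|\to0$.*

*Proof:* See Appendix D.

The theorem determines the mutual information, since $I(\mathbf x;\mathbf y|\mathbf A)=\sum_i\mathbb E\,u_i(y_i,z_i)-\mathbb E\log Z$. For a constant profile with identical priors and channels, it reduces to the formula of [6]. Variance profiles were treated for low-rank matrix estimation in [25]. Our proof does not use either result.

### B. Posterior Marginals

Some symmetry breaking is needed before minimizers can be compared with marginals. In phase retrieval with a symmetric prior, the posterior mean is zero, while the minimizers occur in pairs with means $\pm\hat{\mathbf x}$. We therefore add an observation

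$$
\tilde{\mathbf y}=\sqrt h\,\mathbf x+\mathbf g,\qquad \mathbf g\sim\mathcal N(0,\mathbf I). \tag{8}
$$

Let $J_h$ be (4) with each $P_j$ replaced by the conditional law of $x_j$ given $\tilde y_j$. Let $p^*_j$ be the law of $x_j$ given $(\mathbf y,\tilde{\mathbf y},\mathbf A)$, and let $b_j$ be the $j$th marginal of $b$. Define

$$
\Delta_n(h,\epsilon)=\mathbb E\sup\Big\{\frac1n\sum_j\|b_j-p_j^*\|_{\rm TV}:\ J_h(b)\le\min J_h+\epsilon n\Big\}.
$$

**Theorem 3.** *Under Assumption 1 with a product prior,*

$$
\lim_{\epsilon\to0}\limsup_{n\to\infty}\int_0^1\Delta_n(h,\epsilon)\,dh=0. \tag{9}
$$

*In particular, there is a deterministic sequence $h_n\to0$ with $\Delta_n(h_n,0)\to0$.*

*Proof:* See Appendix E.

No uniqueness of the state evolution fixed point is assumed. The theorem covers all approximate minimizers, so any method that minimizes the LSL-BFE to within $o(n)$ is asymptotically Bayes optimal for most $h$.

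## Conclusions

For matrices with independent entries, the free energy behind sum-product GAMP is an exact variational principle. Its minimum gives the evidence for every bounded prior. For product priors, the minimum has an explicit formula and the minimizers give the posterior marginals.

The results do not provide an efficient algorithm for reaching the minimum, and none is expected in the hard phase. We have also not treated unbounded priors or noiseless channels, and we have not determined when the side information in Theorem 3 can be dropped. Extending Theorem 3 to dependent priors is a natural next step.

## Appendix A: Preliminaries

The constants $C,c>0$ depend only on $L$, unless subscripts indicate otherwise. "With high probability" (w.h.p.) means with probability tending to one. All statements apply to arbitrary sequences of models, so they are uniform over models satisfying Assumption 1. We write $V=-J$.

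### A. Scalar Functions

Let $M_u(p,\tau)=\mathbb Ee^{u(p+\sqrt\tau G)}$. For $\tau>0$,

$$
\phi_u(\mu,\tau)=\min_s\log\mathbb E\,e^{u(\mu+\sqrt\tau G)-s\sqrt\tau G}=\min_p\Big[\log M_u(p,\tau)+\frac{(\mu-p)^2}{2\tau}\Big]. \tag{10}
$$

Indeed, the Gibbs variational principle bounds (5) by the first expression for every $s$. That expression is strictly convex and coercive in $s$. At its minimizer the tilted Gaussian law has mean zero, which gives equality. The second form follows by putting $p=\mu-s\tau$. In particular,

$$
\mathbb E\,u(\mu+\sqrt\tau G)\le\phi_u(\mu,\tau)\le\log M_u(\mu,\tau)\le\sup u. \tag{11}
$$

Suppose that $|u|\le\Lambda$ and that $u$ is $\Lambda$-Lipschitz. By (5), $\phi_u$ is $\Lambda$-Lipschitz in $\mu$ and $1$-Lipschitz in $u$ for the supremum norm. It is $C_\Lambda$-Lipschitz in $\sqrt\tau$, because only $\nu$ of divergence at most $2\Lambda$ matter. Integration by parts shows that the optimal $s$ in (10) is the tilted mean of $u'$, so $|s|\le\Lambda$.

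Assumption 1(c) gives $|\log M_i|\le C(1+y^2+p^2)$ for $\tau\le L$. It also gives $y$ uniformly exponential tails beyond $C|z|$. Hence the functions

$$
k_i(z,p,\tau)=\int p_i(y|z)\log M_i(y,p,\tau)\,dy \tag{12}
$$

are equicontinuous on bounded sets and bounded by $C(1+z^2+p^2)$. Since $H_i(q,\rho)=\mathbb E\,k_i(\sqrt qG+\sqrt{\rho-q}\,G',\sqrt qG,\rho-q)$, the $H_i$ are uniformly bounded and equicontinuous.

By the I-MMSE relation [26], $2\psi_j'(r)=\mathbb E[\mathbb E(X|rX+\sqrt rG)^2]$, which is nondecreasing and lies in $[0,1]$. For $\Psi_i$, let $W$ be a Brownian motion and $Y\sim p_i(\cdot|W_{\rho_i})$. Itô's formula gives

$$
2\Psi_i'(q)=\mathbb E\big[(\partial_p\log M_i(Y,W_q,\rho_i-q))^2\big]=\mathbb E\big[\mathbb E(\partial_zu_i(Y,W_{\rho_i})\,|\,Y,W_{[0,q]})^2\big].
$$

This is nondecreasing in $q$ and at most $C$. Derivatives at endpoints are one-sided, and $\Psi_i'=0$ if $\rho_i=0$.

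### B. Truncation

Fix $R\ge1$ and let $\chi(z)=\min\{1,(|z|-R)_+\}$. Put $u_i^R=(1-\chi)u_i+\chi L$ if $|y|\le R$, and $u_i^R=L$ otherwise. Then $u_i\le u_i^R\le L$.

Each $u_i^R(y,\cdot)$ belongs to the class $\mathcal U_R$ of functions $u\le L$ that are bounded by $\Lambda=CR^2$, are $\Lambda$-Lipschitz, and equal $L$ outside $[-R-1,R+1]$. This class is compact in the supremum norm. Let $\phi_i^R$ and $M_i^R$ be the corresponding functions, and define

$$
V^R(b)=-D(b\|P)+\sum_i\phi_i^R\big((\mathbf A\hat{\mathbf x})_i,(\bar{\mathbf S}\mathbf v)_i\big),\qquad \omega(\mathbf y)=\exp\Big(-\sum_i|y_i|1_{\{|y_i|>R\}}\Big).
$$

We have $\Pr(\|\mathbf A\|>K)\le2e^{-cK^2n}$ for $K\ge C$ [27]. Expanding the trace of the fourth power gives $\mathbb E\|\mathbf S-\bar{\mathbf S}\|^4=O(1/n)$. So w.h.p., replacing $\bar{\mathbf S}$ by $\mathbf S$ changes $V^R$ by $o(n)$, uniformly in $b$. Also, the $y_i$ are independent given $\mathbf x$ and have uniformly exponential tails. Therefore, w.h.p.,

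$$
V(b)\le V^R(b)+o(n)\ \text{ for all }b,\qquad -\log\omega(\mathbf y)\le Ce^{-cR}n+o(n). \tag{13}
$$

For $\tau\le C$, (11) gives $0\le\phi_i^R-\phi_i\le C(1+y^2+\mu^2)$, where $\phi_i=\phi_{u_i(y,\cdot)}$. This gap tends to zero as $R\to\infty$, uniformly for bounded $(y,\mu)$. To see this, note that the optimal $s\sqrt\tau$ in (10) for $u_i$ is bounded for such $(y,\mu)$, and use the same $s$ for $u_i^R$.

### C. Standard Tools

*Gordon's inequality* [13]. Let $X_{\alpha\beta}$ and $Y_{\alpha\beta}$ be centered Gaussian arrays with $\mathbb EX_{\alpha\beta}X_{\alpha'\beta'}\ge\mathbb EY_{\alpha\beta}Y_{\alpha'\beta'}$, with equality when $\alpha=\alpha'$. For any constants $c_{\alpha\beta}$, the variable $\min_\alpha\max_\beta(X_{\alpha\beta}+c_{\alpha\beta})$ stochastically dominates $\min_\alpha\max_\beta(Y_{\alpha\beta}+c_{\alpha\beta})$. The continuous version used below follows by finite approximation.

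*Prékopa's theorem* [28]. If $E\subset\mathbb R^d\times\mathbb R$ is convex, then the Gaussian measure of $\{\mathbf g:(\mathbf g,t)\in E\}$ is log-concave in $t$.

*Weak regularity* [29]. For each $\eta'>0$, the rows and columns can be partitioned into at most $C_{\eta'}$ blocks so that the matrix $\mathbf S'$ of block averages of $\bar{\mathbf S}$ satisfies

$$
|\mathbf f^T(\bar{\mathbf S}-\mathbf S')\mathbf f'|\le\eta'n\quad\text{whenever }\|\mathbf f\|_\infty,\|\mathbf f'\|_\infty\le1. \tag{14}
$$

*Pinning* [19], [20]. Let $[\mathbf x]$ be $\mathbf x$ rounded to a finite grid $\mathcal X$. Choose $t$ uniformly from $\{0,\dots,T-1\}$, and reveal $[\mathbf x]$ at $t$ independent uniform sites. Let $\Gamma$ be the law of $[\mathbf x]$ given these *pins* and any data. The chain rule for mutual information and Pinsker's inequality give

$$
\mathbb E\sum_{j,j'}\|\Gamma_{jj'}-\Gamma_j\otimes\Gamma_{j'}\|_{\rm TV}\le n^2\sqrt{\log|\mathcal X|/T}. \tag{15}
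$$

Given their locations, the pins have entropy at most $T\log|\mathcal X|$.

### D. Proof of Lemma 1

The set of beliefs is weakly compact, $D(\cdot\|P)$ is lower semicontinuous, and $\phi_u$ is continuous by (10) and (11). So a minimizer $b$ exists.

For $\tau>0$, (10) and the heat equation for $M_u$ show that $\phi_u$ is continuously differentiable, with $\partial_\mu\phi_u=s$ and $\partial_\tau\phi_u=-\tau_s/2$ as in (2). Perturb $b$ along segments and use the convexity of $D$. It follows that $b$ minimizes $D(\cdot\|P)$ minus the expectation of the exponent in (3). This proves (3).

Finally, suppose that $(\mathbf S\mathbf v)_i=0$ under the conditions of the last sentence of the lemma. Then some set $E$ has $b(E)=0<P(E)$. Passing to $(1-t)b+tP$ decreases $D$ by at least $t[P(E)\log(1/t)-\log2]$. It decreases each $\phi_i$ by at most $O(t)$, by differentiability when $\tau>0$ and by (11) when $\tau=0$. For small $t$ this contradicts minimality. ∎

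## Appendix B: An Exponential Moment Bound

For a belief $b$, put $\mathbf q(b)=\bar{\mathbf S}\hat{\mathbf x}^2$ and $\boldsymbol\rho(b)=\bar{\mathbf S}(\hat{\mathbf x}^2+\mathbf v)$. For a product prior and deterministic vectors $\mathbf r'\in[0,N]^n$ and $\mathbf w\in[-N,N]^n$, define

$$
B(b)=\sum_iH_i(q_i(b),\rho_i(b))+\sum_j\Big[\psi_j(r_j')-\frac{r_j'\hat x_j^2}2-w_j(\hat x_j^2+v_j-\mathbb Ex_j^2)\Big]. \tag{16}
$$

Below, $\mathbb E_{\mathbf A}$ averages over the unconditional law of $\mathbf A$, with $\mathbf y$ held fixed.

**Proposition 1.** *(a) For every prior and every fixed $R$,*

$$
\int\omega(\mathbf y)\,\mathbb E_{\mathbf A}\sup_be^{V^R(b)}\,d\mathbf y\le\exp\big(Ce^{-cR}n+o(n)\big).
$$

*(b) For a product prior, fixed $R\ge R_0(N)$ and $\delta=R^{-9}$,*

$$
\int\omega(\mathbf y)\,\mathbb E_{\mathbf A}\sup_be^{(1+\delta)V^R(b)-\delta B(b)}\,d\mathbf y\le\exp\big(C\delta n/R+o(n)\big).
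$$

*Proof:* Put $\theta=1+\delta$, with $\delta=0$ in part (a). Fix $R$, $N$ and $\mathbf y$. Let $\eta>0$, and let $\epsilon$ denote any quantity that tends to zero with $\eta$, uniformly in $\mathbf y$ and in large $n$.

**Step 1: Rounding.** The supremum is at most $e^{C_Nn}$, and $\int\omega\,d\mathbf y\le(CR)^m$. So for large $K_0=K_0(R,N)$, the event $\|\mathbf A\|>K_0$ contributes less than one to the integral.

Round each $\hat x_j$ and $v_j$ toward zero to a multiple of $\eta$, and call the result $a=(\tilde{\mathbf x},\tilde{\mathbf v})$. There are at most $(C/\eta)^{2n}$ values of $a$. Let $c(a)$ be the supremum of $-\theta D(b\|P)-\delta B(b)$ over beliefs that round to $a$. When $\|\mathbf A\|\le K_0$, the exponent is at most $\epsilon n$ plus

$$
\max_a\Big[c(a)+\theta\sum_i\phi_i^R\big((\mathbf A\tilde{\mathbf x})_i,(\bar{\mathbf S}\tilde{\mathbf v})_i\big)\Big]. \tag{17}
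$$

We bound the unrestricted exponential moment of (17).

**Step 2: Reduction to a Gaussian block matrix.** Mollify each $\phi_i^R$ in its first argument at scale $\eta$. Replace the maximum by $\beta^{-1}\log\sum_ae^{\beta[\cdots]}$ with $\beta=\eta^{-2}$. The resulting function $\mathcal H(\mathbf A)$ is within $\epsilon n$ of (17). Its first three derivatives in any one entry of $\mathbf A$ are bounded by $C_{R,\eta}$.

Expand $e^{\mathcal H}$ to second order around $A_{ij}=0$. The remainder is at most $C_{R,\eta}|A_{ij}|^3e^{C_{R,\eta}|A_{ij}|}$ times the value at zero. Hence replacing $A_{ij}$ by a Gaussian of the same variance multiplies $\mathbb Ee^{\mathcal H}$ by $1+O(n^{-3/2})$. Replacing all entries costs a factor $e^{O(\sqrt n)}$.

Next move the variances linearly from $\bar{\mathbf S}$ to the matrix $\mathbf S'$ of (14). The derivative of $\mathbb Ee^{\mathcal H}$ along this path is

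$$
\frac12\mathbb E\Big[e^{\mathcal H}\sum_{i,j}(S'_{ij}-\bar S_{ij})\big(\partial_{ij}^2\mathcal H+(\partial_{ij}\mathcal H)^2\big)\Big].
$$

The last factor is a linear combination of Gibbs averages, over one or two copies of $a$, of bounded products $f_if'_j$. By (14), the derivative is at most $C_{R,\eta}\eta'n\,\mathbb Ee^{\mathcal H}$ in absolute value. Choose $\eta'\le\eta$ so that this step costs $e^{\epsilon n}$, and then undo the smoothing.

Put $\mathbf q=\mathbf S'\tilde{\mathbf x}^2$ and $\boldsymbol\tau=\mathbf S'\tilde{\mathbf v}$. By (14) and equicontinuity, we may replace $\bar{\mathbf S}\tilde{\mathbf v}$ by $\boldsymbol\tau$ in (17), and $(\mathbf q(b),\boldsymbol\rho(b))$ by $(\mathbf q,\mathbf q+\boldsymbol\tau)$ in (16). The cost is again $e^{\epsilon n}$.

**Step 3: Classes.** Group the values of $a$ according to the sums of $\tilde x_j^2$ and of $\tilde v_j$ over each column block. This gives polynomially many classes $\mathcal T$, none depending on $\mathbf y$. The vectors $\mathbf q$ and $\boldsymbol\tau$ are constant on each class.

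Refine the row blocks so that the functions $u_i^R(y_i,\cdot)$ in each block are within $\eta$ of one another. The number of blocks stays bounded, by compactness of $\mathcal U_R$. Denote by $m_k$, $q_k$, $\tau_k$ and $S'_{kj}$ the size of row block $k$ and its common values.

Divide $\mathbb R$ into finitely many closed intervals, including two half-lines, on each of which $\phi_u(\cdot,\tau)$ varies by at most $\eta$ for all $u\in\mathcal U_R$ and $\tau\le L$. An *orbit* $K_k\subset\mathbb R^{m_k}$ is the union of all coordinate permutations of a box $I_1\times\dots\times I_{m_k}$, where the $I$'s are such intervals, listed in nondecreasing order.

Polynomially many products $K=\prod_kK_k$ cover $\mathbb R^m$. On each of them, $\Phi(\boldsymbol\mu)=\sum_i\phi_i^R(\mu_i,\tau_i)$ is within $\epsilon n$ of its supremum $\Phi_K$. It therefore suffices to bound

$$
Q=e^{\theta\Phi_K}\,\mathbb E\max_{a\in\mathcal T}e^{c(a)}1_{\{\mathbf A\tilde{\mathbf x}\in K\}}
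$$

for each pair $(\mathcal T,K)$.

**Step 4: Gaussian comparison.** Take any $\lambda_k\ge0$ and put $r_j=\sum_kS'_{kj}\lambda_k^2$. Let $(a,\boldsymbol\mu)$ range over $\mathcal T\times K$, and let $\mathbf s=(\mathbf s_k)$ range over $\|\mathbf s_k\|=\theta\lambda_k$. With independent standard Gaussian $G$, $\mathbf g_k$ and $\mathbf g'$, compare

$$
X=\mathbf s^T\mathbf A\tilde{\mathbf x}+\theta\Big(\sum_k\lambda_k^2q_k\Big)^{1/2}G,\qquad Y=\sum_k\sqrt{q_k}\,\mathbf g_k^T\mathbf s_k-\theta\sum_j\sqrt{r_j}\,g_j'\tilde x_j.
$$

Let $l$ index the column blocks. The covariance of $X$ minus that of $Y$ is

$$
\sum_{k,l}S'_{kl}\big(\theta^2\lambda_k^2-\mathbf s_k^T\mathbf s'_k\big)\big(\|\tilde{\mathbf x}_l\|^2-\tilde{\mathbf x}_l^T\tilde{\mathbf x}'_l\big).
$$

This is nonnegative, and it vanishes when $\tilde{\mathbf x}=\tilde{\mathbf x}'$. Apply Gordon's inequality with offsets $-\mathbf s^T\boldsymbol\mu-c(a)$, minimizing over $(a,\boldsymbol\mu)$ and maximizing over $\mathbf s$, and take expectations of $e^{-\min\max}$.

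On the $X$ side, the maximum over $\mathbf s$ produces the distances from the blocks of $\mathbf A\tilde{\mathbf x}$ to the $K_k$, which vanish on the event in $Q$. On the $Y$ side, it produces $d_k=\operatorname{dist}(\sqrt{q_k}\,\mathbf g_k,K_k)$. Using $\sum_k\lambda_k^2q_k=\sum_jr_j\tilde x_j^2$ and $\sum_k\lambda_k^2\tau_k=\sum_jr_j\tilde v_j$, we obtain

$$
Q\le\Big[e^{\theta\Phi_K}\prod_k\mathbb E\,e^{-\theta(\lambda_kd_k-\lambda_k^2\tau_k/2)}\Big]\cdot\mathbb E\max_{a\in\mathcal T}\exp\Big(c(a)+\theta\sum_j\Big[\sqrt{r_j}\,g_j'\tilde x_j-\frac{r_j}2(\theta\tilde x_j^2+\tilde v_j)\Big]\Big). \tag{18}
$$

**Step 5: Choice of the multipliers.** Fix a row block and drop its index. We first show that $\Omega(t)=\Pr(d\le t)$ is log-concave.

Sorting two vectors does not increase their distance. Hence the distance from a sorted vector to the orbit equals its distance to the sorted box. By symmetry, $\Omega(t)$ is $m_k!$ times the probability that $\mathbf g$ is sorted and that $\sqrt q\,\mathbf g$ lies within $t$ of this box. These conditions define a convex set of pairs $(\mathbf g,t)$, so Prékopa's theorem applies.

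Let $\bar\lambda=\Lambda\sqrt{m_k}$ and $\ell(t)=\max_{0\le\lambda\le\bar\lambda}(\lambda t-\lambda^2\tau/2)$. The function $\log\Omega(t)-\theta(\lambda t-\lambda^2\tau/2)$ is concave in $t$ and convex in $\lambda$. By the minimax theorem, some $\lambda\in[0,\bar\lambda]$ satisfies

$$
e^{\theta\lambda^2\tau/2}\,\Xi=\sup_t\Omega(t)e^{-\theta\ell(t)}\le\mathbb Ee^{-\theta\ell(d)},\qquad\text{where }\ \Xi=\sup_t\Omega(t)e^{-\theta\lambda t}.
$$

Moreover,

$$
\mathbb Ee^{-\theta\lambda d}\le\int_0^\infty\min\{\Xi,e^{-t}\}\,dt=\Xi\,(1+\log(1/\Xi)).
$$

Since $d\le C_{R,\eta}\sqrt n$ with probability at least one half, $\log(1/\Xi)=O(n)$. With this choice of $\lambda$, the block's factor in (18) is therefore at most $O(n)\,\mathbb Ee^{-\theta\ell(d)}$.

For any vectors $\boldsymbol\mu,\mathbf p$ on the block,

$$
\sum_i\phi_i^R(\mu_i,\tau)-\ell(\|\boldsymbol\mu-\mathbf p\|)\le\sum_i\log M_i^R(y_i,p_i,\tau).
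$$

For $\|\boldsymbol\mu-\mathbf p\|\le\tau\bar\lambda$ this follows from (10). For larger distances, move $\boldsymbol\mu$ toward $\mathbf p$. The sum on the left is $\bar\lambda$-Lipschitz and $\ell$ has slope $\bar\lambda$ there, so the left side does not decrease.

Apply this with $\mathbf p=\sqrt q\,\mathbf g$ and $\boldsymbol\mu$ a nearest point of the orbit. The first factor of (18) is then at most

$$
e^{\epsilon n}\prod_i\mathbb E\,M_i^R(y_i,\sqrt{q_i}G,\tau_i)^\theta. \tag{19}
$$

Our choice of multipliers also ensures that $r_j\le\bar r:=L^2\Lambda^2=CR^4$.

**Step 6: The input factor.** The second factor of (18) has integrand at most $\exp(C_{R,N}(n+\|\mathbf g'\|_1))$. We may therefore restrict to $\|\mathbf g'\|_1\le K_1n$ for a large $K_1(R,N)$, and then undo the rounding at cost $e^{\epsilon n}$.

In part (a), the Gibbs variational principle bounds what remains by

$$
\mathbb E\int\exp\Big(\sum_j[\sqrt{r_j}\,g_j'x_j-r_jx_j^2/2]\Big)P(d\mathbf x)=1.
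$$

In part (b), take $R$ so large that $N\le\bar r$ and $\delta\bar r\le1$. Extract the constant $\exp(-\delta\sum_iH_i(q_i,q_i+\tau_i))$. Since $D(b\|P)\ge\sum_jD(b_j\|P_j)$, what remains is bounded by a product over sites. Dropping the site index and writing $b[f]=\int f\,db$, each factor is

$$
\mathbb E\sup_b\exp\Big\{\theta\Big(\sqrt rG\,b[x]-\frac r2b[x^2]-D(b\|P)\Big)+\delta\Big(\frac{r'-\theta r}2b[x]^2+w\,(b[x^2]-P[x^2])-\psi(r')\Big)\Big\}.
$$

Let $\vartheta=\sqrt rG$ and $\pi(dx)=e^{\vartheta x-rx^2/2}P(dx)/\zeta(\vartheta,r)$. The first parenthesis equals $\log\zeta(\vartheta,r)-D(b\|\pi)$. By Pinsker's inequality, replacing $b$ by $\pi$ in the second parenthesis changes it by at most $C\bar r\sqrt{D(b\|\pi)}$. So the supremum exceeds its value at $b=\pi$ by at most a factor $e^{C\delta^2\bar r^2}$.

One power of $\zeta$ changes the law of $\vartheta$ to that of $rX+\sqrt rG$. Under this law, the site factor is at most $e^{C\delta^2\bar r^2}\mathbb Ee^{\delta U}$, where

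$$
U=\log\zeta(\vartheta,r)+\frac{r'-r}2\pi[x]^2+w\,(\pi[x^2]-P[x^2])-\psi(r').
$$

We have $|U|\le C\bar r(1+|G|)$. By convexity, $\mathbb EU=\psi(r)+(r'-r)\psi'(r)-\psi(r')\le0$. A second-order expansion now bounds each site factor by $e^{C\delta^2\bar r^2}\le e^{C\delta/R}$.

**Step 7: Integration over $\mathbf y$.** The bounds of Steps 5 and 6 no longer involve $K$ or the multipliers. Since $M_i\le M_i^R\le e^L$ and $q_i+\tau_i\le L$,

$$
\int e^{-|y|1_{\{|y|>R\}}}\,\mathbb E\,M_i^R(y,\sqrt{q_i}G,\tau_i)^\theta\,dy\le\mathbb E\int M_i^{1+\delta}\,dy+Ce^{-cR}\le\exp\big(\delta H_i(q_i,q_i+\tau_i)+C\delta^2+Ce^{-cR}\big).
$$

The last inequality uses the fact that $M_i$ is a density in $y$, under which $\log M_i$ is at most $L$ and has bounded second moment. The terms $\delta H_i$ cancel the constant extracted in Step 6. Sum over the polynomially many classes, and let $n\to\infty$ and then $\eta\to0$. ∎

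## Appendix C: Proof of Theorem 1

### A. No Belief Has Too Small a Free Energy

The data $(\mathbf y,\mathbf A)$ have density $Z$ with respect to $d\mathbf y$ times the law of $\mathbf A$. So the integral in Proposition 1(a) equals $\mathbb E[\omega\sup_be^{V^R(b)}/Z]$. Markov's inequality and (13) give, w.h.p.,

$$
\sup_bV(b)-o(n)\le\sup_bV^R(b)\le\log Z+Ce^{-cR}n+o(n). \tag{20}
$$

Here $R$ is arbitrary. The argument applies unchanged when $V$ and $V^R$ are built from another model. This proves the second statement of the theorem and half of the first.

### B. A Bound for Weakly Correlated Measures

Let $\bar P$ be a prior on $\mathcal X^n$, with $\mathcal X\subset[-1,1]$ finite. For a collection $\mathbf t$ of $n$ distributions on $\mathcal X$, let $I(\mathbf t)$ be the minimum of $D(\beta\|\bar P)$ over laws $\beta$ with marginals $\mathbf t$. The function $I$ is convex. We write $I(\Gamma)$ for its value at the marginals of $\Gamma$.

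**Proposition 2.** *Given $R$, $\mathcal X$ and $\epsilon>0$, there is $\gamma>0$ such that the following holds w.h.p. over $\mathbf A$. For all $u_1,\dots,u_m\in\mathcal U_R$ and all $\Gamma\ll\bar P$ with $\sum_{j,j'}\|\Gamma_{jj'}-\Gamma_j\otimes\Gamma_{j'}\|_{\rm TV}\le\gamma n^2$,*

$$
\mathbb E_\Gamma\sum_iu_i((\mathbf A\mathbf x)_i)-D(\Gamma\|\bar P)\le\sum_i\phi_{u_i}\big((\mathbf A\hat{\mathbf x})_i,(\bar{\mathbf S}\mathbf v)_i\big)-I(\Gamma)+\epsilon n,
$$

*where $\hat{\mathbf x}$ and $\mathbf v$ are the means and variances of $\Gamma$.*

*Proof:* Consider $k\geq2$ points $\mathbf x^1,\dots,\mathbf x^k\in\mathcal X^n$. Let $\bar{\mathbf x}$ be their average, and put $\mathbf e^l=\mathbf x^l-\bar{\mathbf x}$. Define

$$
C_i^{ll'}=\sum_j\bar S_{ij}e_j^le_j^{l'},\qquad \hat\tau_i=\frac1{k-1}\sum_lC_i^{ll}.
$$

Call row $i$ *good* if $|C_i^{ll'}-\hat\tau_i(1_{\{l=l'\}}-1/k)|\le\gamma_1$ for all $l,l'$. This notion does not involve $\mathbf A$.

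*A one-row estimate.* If $\gamma_1$ is small in terms of $k$ and $R$, and $n$ is large, then every good row satisfies

$$
\mathbb E_{\mathbf A}\exp\Big(\sum_lu(\mu+(\mathbf A\mathbf e^l)_i)-k\phi_u(\mu,\hat\tau_i)\Big)\le e^{C_R\sqrt k} \tag{21}
$$

for all $u\in\mathcal U_R$ and all $\mu$. To prove this, put $f(t)=u(\mu+t)-st-\phi_u(\mu,\hat\tau_i)$, with $s$ optimal in (10), or $s=0$ if $\hat\tau_i=0$. Then $f$ is $2\Lambda$-Lipschitz, $|f(0)|\le2\Lambda$, and $\mathbb Ee^{f(\sqrt{\hat\tau_i}G)}=1$. Since $\sum_l\mathbf e^l=0$, the exponent in (21) equals $\sum_lf((\mathbf A\mathbf e^l)_i)$.

Let $G^1,\dots,G^k$ be independent standard Gaussians with average $\bar G$. This average is independent of the differences $G^l-\bar G$, so

$$
1=\mathbb Ee^{\sum_lf(\sqrt{\hat\tau_i}G^l)}\ge\mathbb Ee^{\sum_lf(\sqrt{\hat\tau_i}(G^l-\bar G))}\;\mathbb Ee^{-2\Lambda k\sqrt{\hat\tau_i}|\bar G|}.
$$

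By Jensen's inequality, the last factor is at least $e^{-C_R\sqrt k}$. The central limit theorem in dimension $k$ now gives (21). It applies uniformly because the row sums are uniformly sub-Gaussian and the functions $f$ are equicontinuous.

*A reference measure.* Let $\mathbf t$ be the collection of empirical distributions of $(x_j^1,\dots,x_j^k)$. It takes at most $N_k=(k+1)^{|\mathcal X|n}$ values. Under $\bar P^{\otimes k}$ conditioned on a value of $\mathbf t$, each $\mathbf x^l$ has marginals $\mathbf t$. Superadditivity of the divergence therefore gives $\bar P^{\otimes k}(\mathbf t)\le e^{-kI(\mathbf t)}$.

Consequently $\nu=N_k^{-1}e^{kI(\mathbf t)}\bar P^{\otimes k}$ has mass at most one. By convexity of $I$,

$$
D(\Gamma^{\otimes k}\|\nu)\le k[D(\Gamma\|\bar P)-I(\Gamma)]+|\mathcal X|n\log(k+1). \tag{22}
$$

*A union bound.* Let each $\tilde u_i$ range over a finite $\eta$-net of $\mathcal U_R$, and let $\tilde{\boldsymbol\mu}$ range over the points of $\eta\mathbb Z^m$ of norm at most $C\sqrt n$. There are at most $e^{C_{R,\eta}n}$ choices. For each choice put

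$$
\mathcal L=\sum_{i\text{ good}}\Big[\sum_l\tilde u_i(\tilde\mu_i+(\mathbf A\mathbf e^l)_i)-k\phi_{\tilde u_i}(\tilde\mu_i,\hat\tau_i)\Big].
$$

By (21), independence of the rows and Markov's inequality, w.h.p. every choice satisfies $\log\int e^{\mathcal L}d\nu\le(C_R\sqrt k+C_{R,\eta})n$. The Gibbs variational principle then gives, for all $\Gamma$,

$$
\mathbb E_{\Gamma^{\otimes k}}\mathcal L\le D(\Gamma^{\otimes k}\|\nu)+(C_R\sqrt k+C_{R,\eta})n. \tag{23}
$$

*Evaluation.* Suppose $\|\mathbf A\|\le C$, and take the choice nearest to $(u_i,(\mathbf A\hat{\mathbf x})_i)_i$. Under $\Gamma^{\otimes k}$ we have $\mathbb E\|\bar{\mathbf x}-\hat{\mathbf x}\|^2\le n/k$. The hypothesis on $\Gamma$ gives

$$
\mathbb E\Big(\sum_j\bar S_{ij}(x_j^l-\hat x_j)(x_j^{l'}-\hat x_j)-1_{\{l=l'\}}(\bar{\mathbf S}\mathbf v)_i\Big)^2\le C\gamma.
$$

So, as $\gamma\to0$, each row is good with probability tending to one, and $\hat\tau_i\to(\bar{\mathbf S}\mathbf v)_i$ in mean. It follows that

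$$
\frac1k\mathbb E_{\Gamma^{\otimes k}}\mathcal L\ge\mathbb E_\Gamma\sum_iu_i((\mathbf A\mathbf x)_i)-\sum_i\phi_{u_i}\big((\mathbf A\hat{\mathbf x})_i,(\bar{\mathbf S}\mathbf v)_i\big)-\big[C_R(\eta+k^{-1/2})+o_\gamma(1)\big]n.
$$

Combine this with (22) and (23), choosing $\eta$, $k$, $\gamma_1$ and $\gamma$ in that order. ∎

### C. Some Belief Attains the Evidence

Fix $\epsilon>0$. We choose $R$ large, then a fine grid $\mathcal X$, and then $T$ large. Let $\Gamma'$ be the law of $\mathbf x$ given the data and the pins. Let $\Gamma$ and $\bar P$ be the rounded versions of $\Gamma'$ and $P$. By (1),

$$
\mathbb E_{\Gamma'}\sum_iu_i(y_i,(\mathbf A\mathbf x)_i)-D(\Gamma'\|P)=\log Z+\log\Pr(\text{pinned values}\,|\,\mathbf y,\mathbf A).
$$

The last term is nonpositive with mean at least $-T\log|\mathcal X|$. Increase $u_i$ to $u_i^R$, and round $\mathbf x$ at a cost of at most $\epsilon n$. By (15), Proposition 2 applies to $\Gamma$ with probability at least $1-\epsilon$.

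Let $\beta$ attain $I(\Gamma)$, and set $b(d\mathbf x)=P(d\mathbf x)\,\beta([\mathbf x])/\bar P([\mathbf x])$. Then $D(b\|P)=I(\Gamma)$, and data processing gives

$$
D(\Gamma'\|P)-D(b\|P)\ge D(\Gamma\|\bar P)-I(\Gamma). \tag{24}
$$

If $P$ is a product measure, we instead take $b=\prod_j\Gamma_j'$. Then (24) still holds. Its two sides are the divergences of $\Gamma'$ and of $\Gamma$ from the products of their own marginals, and rounding can only decrease that divergence.

In both cases, the means and variances of $b$, $\Gamma$ and $\Gamma'$ agree up to a constant times the grid spacing. Proposition 2 therefore gives $V^R(b)\ge\log Z-C\epsilon n$.

It remains to remove the truncation. The vector $\mathbf A\hat{\mathbf x}$ differs from $\mathbb E(\mathbf z|\mathbf y,\mathbf A,\text{pins})$ by at most $C\sqrt n$ times the grid spacing, in Euclidean norm. The components of the latter vector have bounded fourth moments by Jensen's inequality, and so do the $y_i$. Also $(\mathbf S\mathbf v)_i\le\|\mathbf A\|^2$.

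The bounds on $\phi_i^R-\phi_i$ in Appendix A now show that $V^R(b)-V(b)\le\epsilon n$ with probability at least $1-\epsilon$, for large $R$ and a fine grid. Thus, for large $n$,

$$
\Pr\big(V(b)\ge\log Z-C\epsilon n\big)\ge1-C\epsilon. \tag{25}
$$

Together with (20), this proves the theorem. ∎

## Appendix D: Proof of Theorem 2

With the additional observation (8), define

$$
Z_h=\int e^{\sqrt h\,\tilde{\mathbf y}^T\mathbf x-h\|\mathbf x\|^2/2}\prod_ip_i(y_i|(\mathbf A\mathbf x)_i)\,P(d\mathbf x),\qquad F(h)=\mathbb E\log Z_h.
$$

This $Z_h$ is the density of the data when $\tilde{\mathbf y}$ is given the standard Gaussian reference measure. We prove both bounds for $h\in[0,1]$, since this is needed in Appendix E.

### A. The Lower Bound

We show that

$$
F(h)\ge\mathcal F_h^*-o(n). \tag{26}
$$

Fix $\mathbf q$ and put $\sigma_i=2\Psi_i'(q_i)\le C$. For each row $i$, introduce a substitute observation $\mathbf y_i'$ with components $(\sigma_i\bar S_{ij})^{1/2}x_j$ plus independent standard Gaussian noise. Given only $\tilde{\mathbf y}$ and all the substitutes, the expected log density of the data is $\sum_j\psi_j(r_j+h)$.

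We replace the substitutes by the true rows one at a time. Throughout, we condition on pins, which changes the two endpoints by at most $T\log|\mathcal X|$. By (15), we can choose the pins so that $n^{-2}\sum_{j,j'}\mathbb E|\operatorname{cov}(x_j,x_{j'})|\le\epsilon^2$ for each conditional law that appears below.

Let $\mathcal D$ consist of the pins, $\tilde{\mathbf y}$, the true rows before $i$ and the substitutes after $i$. Write $\mathbf A_i$ for row $i$ of $\mathbf A$. The $i$th replacement changes the expected log density by

$$
\mathbb E\log p(y_i|\mathbf A_i,\mathcal D)-\mathbb E\log p(\mathbf y_i'|\mathcal D). \tag{27}
$$

Let $\hat{\mathbf x}=\mathbb E(\mathbf x|\mathcal D)$ and $\hat q=\sum_j\bar S_{ij}\hat x_j^2$.

For the second term of (27), scale the signal-to-noise ratio of $\mathbf y_i'$ by $t\in[0,1]$, and let $\hat{\mathbf x}(t)$ be the resulting posterior mean. By the I-MMSE relation, that term equals $\frac{\sigma_i}2\int_0^1\sum_j\bar S_{ij}\mathbb E\hat x_j(t)^2dt$. The derivative of the integrand is

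$$
\sigma_i\sum_{j,j'}\bar S_{ij}\bar S_{ij'}\,\mathbb E\operatorname{cov}_t(x_j,x_{j'})^2\le C\epsilon^2.
$$

So the second term is at most $\Psi_i'(q_i)\mathbb E\hat q+C\epsilon^2$.

For the first term, the true conditional density has a larger expected logarithm than any other density. We compare it with $M_i(\cdot,\mathbf A_i\hat{\mathbf x},(\rho_i-\hat q)_+)$ and obtain the lower bound $\mathbb E\,k_i(\mathbf A_i\mathbf x,\mathbf A_i\hat{\mathbf x},(\rho_i-\hat q)_+)$, with $k_i$ as in (12).

The row $\mathbf A_i$ is independent of $(\mathbf x,\hat{\mathbf x})$. In mean square, $\sum_j\bar S_{ij}x_j^2=\rho_i+o(1)$ by independence of the $x_j$, and $\sum_j\bar S_{ij}x_j\hat x_j=\hat q+O(\epsilon)$ by pinning. By Cauchy–Schwarz, these estimates also make $(\hat q-\rho_i)_+$ small.

The two-dimensional central limit theorem and the equicontinuity of $k_i$ now bound the first term below by $\mathbb E\Psi_i(\min\{\hat q,\rho_i\})$, up to an error that vanishes as $n\to\infty$ and $\epsilon\to0$. By convexity, (27) is at least $\Psi_i(q_i)-q_i\Psi_i'(q_i)$, up to such an error. Summing over $i$ proves (26).

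### B. The Upper Bound

**Proposition 3.** *For each $h\in[0,1]$ and $\epsilon>0$, there is $\epsilon'>0$ such that, w.h.p., every $b$ with $V(b)\ge\log Z-\epsilon'n$ satisfies*

$$
V(b)+\frac h2\|\hat{\mathbf x}\|^2+\|\boldsymbol\rho(b)-\boldsymbol\rho\|_1\le\mathcal F_h^*+\epsilon n. \tag{28}
$$

*Proof:* Apply Markov's inequality to Proposition 1(b), as in (20). For fixed $(\mathbf r',\mathbf w)$, w.h.p. all $b$ satisfy

$$
V(b)-\log Z+\delta\,(V(b)-B(b))\le C\delta n/R+o(n).
$$

Choose $R$ large and then $\epsilon'\le\epsilon\delta$. The beliefs under consideration then satisfy $V(b)\le B(b)+2\epsilon n$.

By (14), the vectors $\bar{\mathbf S}^T\mathbf f$ with $\mathbf f$ bounded have an $\ell_1$-net of accuracy $\epsilon n$ whose size does not grow with $n$. Since $B$ is Lipschitz in $(\mathbf r',\mathbf w)$ for the $\ell_1$ norm, a union bound lets us choose vectors of this form depending on $b$, at a cost of $C\epsilon n$. Take

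$$
\tilde q_i=\min\{q_i(b),\rho_i\},\qquad r_j'=h+2\sum_i\bar S_{ij}\Psi_i'(\tilde q_i),\qquad \mathbf w=N_0\,\bar{\mathbf S}^T\operatorname{sgn}(\boldsymbol\rho(b)-\boldsymbol\rho).
$$

Since $q_i(b)\le\rho_i(b)$, we have $|q_i(b)-\tilde q_i|\le|\rho_i(b)-\rho_i|$. By equicontinuity, we can fix $N_0=N_0(\epsilon)$, before choosing $R$, so that

$$
H_i(q_i(b),\rho_i(b))\le\Psi_i(\tilde q_i)+\epsilon+(N_0-1)|\rho_i(b)-\rho_i|.
$$

Substitute this in (16), and use $\Psi_i'\ge0$ and $q_i(b)\ge\tilde q_i$. We get

$$
B(b)\le\mathcal F_h(\tilde{\mathbf q})-\frac h2\|\hat{\mathbf x}\|^2-\|\boldsymbol\rho(b)-\boldsymbol\rho\|_1+\epsilon m.
$$

Rescaling $\epsilon$ gives (28). ∎

Theorem 1 and (28) with $h=0$ show that $\log Z\le\mathcal F_0^*+\epsilon n$ w.h.p. Since $\log Z\le Lm$ and $\mathcal F_0^*\ge-Cn$, it follows that $\mathbb E(\log Z-\mathcal F_0^*)_+=o(n)$. Combining this with (26) proves Theorem 2. ∎

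## Appendix E: Proof of Theorem 3

Given $\tilde{\mathbf y}$, the model again has a product prior, so all the results above apply conditionally. Adding $\sum_j\log\zeta_j(\sqrt h\,\tilde y_j,h)$ to the conditional log evidence gives $\log Z_h$. Adding it to $-J_h$ gives

$$
V_h(b;\tilde{\mathbf y})=V(b)+\sqrt h\,\tilde{\mathbf y}^T\hat{\mathbf x}-\frac h2\sum_j(\hat x_j^2+v_j).
$$

Let $\mathbf x^*$ be the posterior mean. By the I-MMSE relation, $F$ is convex and $2F'(h)=\mathbb E\|\mathbf x^*\|^2\le n$.

Call $b$ a *near-minimizer* if $J_h(b)\le\min J_h+\epsilon n$. Let $b$ be any near-minimizer selected measurably from the data. Fix $h>0$ and $0<\kappa<\sqrt h$. Below, $\xi$ denotes a quantity that tends to zero when $n\to\infty$ and then $\epsilon\to0$.

### A. The Posterior Means

*The norm.* Apply (28) to the conditional model, with $\kappa$ in place of $h$, and use (26) and Theorems 1 and 2. Two independent observations of the form (8) with strengths $h$ and $\kappa$ are equivalent to one of strength $h+\kappa$. Averaging over $\tilde{\mathbf y}$ therefore gives

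$$
\mathbb E\|\hat{\mathbf x}\|^2\le\frac2\kappa[F(h+\kappa)-F(h)]+\xi n\le2F'(h+\kappa)+\xi n. \tag{29}
$$

*The overlap.* Put $\tilde{\mathbf y}'=\tilde{\mathbf y}-\kappa\mathbf x$ and $h'=(\sqrt h-\kappa)^2$. The data $(\mathbf y,\tilde{\mathbf y}',\mathbf A)$ follow the model of strength $h'$, with density $Z_{h'}$.

Apply Proposition 1(a) to the priors obtained by tilting with $\tilde{\mathbf y}'$ at strength $h$. Multiply by $\prod_j\zeta_j(\sqrt h\,\tilde y_j',h)$, whose standard Gaussian integral is one, and integrate over $\tilde{\mathbf y}'$. As in (20), Markov's inequality gives $\sup_bV_h(b;\tilde{\mathbf y}')\le\log Z_{h'}+o(n)$ w.h.p.

On the other hand, Theorem 1 gives, w.h.p.,

$$
V_h(b;\tilde{\mathbf y}')=V_h(b;\tilde{\mathbf y})-\kappa\sqrt h\,\hat{\mathbf x}^T\mathbf x\ge\log Z_h-\kappa\sqrt h\,\hat{\mathbf x}^T\mathbf x-\xi n.
$$

Since $|\log Z_h-\log Z_{h'}|\le C(n+\|\mathbf g\|_1)$, we may take expectations:

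$$
\mathbb E\,\hat{\mathbf x}^T\mathbf x\ge\frac{F(h)-F(h')}{\kappa\sqrt h}-\xi n\ge2F'(h')-\frac{\kappa n}{2\sqrt h}-\xi n. \tag{30}
$$

Because $b$ depends only on the data, $\mathbb E\,\hat{\mathbf x}^T\mathbf x=\mathbb E\,\hat{\mathbf x}^T\mathbf x^*$. Thus (29) and (30) give

$$
\mathbb E\|\hat{\mathbf x}-\mathbf x^*\|^2\le2F'(h+\kappa)+2F'(h)-4F'(h')+\kappa n/\sqrt h+\xi n.
$$

The function $F'$ is monotone and bounded by $n/2$, and $0\le h-h'\le2\kappa$. So the integral of the right side over $[h_0,1]$ is at most $(C\kappa/\sqrt{h_0}+\xi)n$. Let $\kappa\to0$ and then $h_0\to0$.

From now on, take $h$ uniform on $[0,1]$. Since the selection was arbitrary, we have shown that the supremum of $\|\hat{\mathbf x}-\mathbf x^*\|^2/n$ over all near-minimizers tends to zero in probability, as $n\to\infty$ and then $\epsilon\to0$.

### B. The Full Marginals

Let $b$ and $b'$ be any two near-minimizers. We may replace each by the product of its marginals, since this does not increase $J_h$.

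Apply (28) to the conditional model with no further side information. Together with Theorem 2, it shows that $\boldsymbol\rho(b)$ and $\boldsymbol\rho(b')$ are both within $\xi n$ of the conditional $\boldsymbol\rho$ in $\ell_1$. Their means are also close, so $\|\bar{\mathbf S}(\mathbf v-\mathbf v')\|_1\le\xi n$.

Let $b''=\prod_j\frac12(b_j+b_j')$. For fixed $R$, the output terms of $V^R$ at $b$, $b'$ and $b''$ then agree to within $\xi n$. The divergence term improves by the Jensen–Shannon divergences of the marginals, so Pinsker's inequality gives

$$
V^R(b'')\ge\frac{V^R(b)+V^R(b')}2+\frac12\sum_j\|b_j-b_j'\|_{\rm TV}^2-\xi n.
$$

Now use (20) in the conditional model for the left side, and (13) and Theorem 1 for the right side. We obtain $\sum_j\|b_j-b_j'\|_{\rm TV}^2\le(Ce^{-cR}+\xi)n$. Since $R$ is arbitrary, all near-minimizers agree in average total variation.

By (25) and (20), the product $b'$ of the pinned posterior marginals is a near-minimizer with probability as close to one as we wish. Averaging $b_j'$ over the pins, given the data, yields $p_j^*$. For any $b$ selected from the data, convexity of the total variation norm gives

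$$
\mathbb E\sum_j\|b_j-p_j^*\|_{\rm TV}\le\mathbb E\sum_j\|b_j-b_j'\|_{\rm TV}\le\xi n.
$$

This proves (9). In particular, the average of $\Delta_n(h,0)$ over any fixed interval $(0,h_0]$ tends to zero, and a diagonal choice gives the sequence $h_n$. ∎

## References

[1] S. Rangan, "Generalized approximate message passing for estimation with random linear mixing," *Proc. IEEE ISIT*, 2011.

[2] S. Rangan, P. Schniter, E. Riegler, A. K. Fletcher, and V. Cevher, "Fixed points of generalized approximate message passing with arbitrary matrices," arXiv:1301.6295.

[3] S. Rangan, P. Schniter, A. K. Fletcher, and S. Sarkar, "On the convergence of approximate message passing with arbitrary matrices," arXiv:1402.3210.

[4] S. Rangan, A. K. Fletcher, P. Schniter, and U. S. Kamilov, "Inference for generalized linear models via alternating directions and Bethe free energy minimization," arXiv:1501.01797.

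[5] A. Javanmard and A. Montanari, "State evolution for general approximate message passing algorithms, with applications to spatial coupling," arXiv:1211.5164.

[6] J. Barbier, F. Krzakala, N. Macris, L. Miolane, and L. Zdeborová, "Optimal errors and phase transitions in high-dimensional generalized linear models," arXiv:1708.03395.

[7] F. Krzakala, A. Manoel, E. W. Tramel, and L. Zdeborová, "Variational free energies for compressed sensing," *Proc. IEEE ISIT*, 2014.

[8] J. Qiu and S. Sen, "The TAP free energy for high-dimensional linear regression," arXiv:2203.07539.

[9] M. Celentano, Z. Fan, L. Lin, and S. Mei, "Mean-field variational inference with the TAP free energy: Geometric and statistical properties in linear models," arXiv:2311.08442.

[10] Z. Yu and J. Liu, "Proof of the TAP free energy for high-dimensional linear regression with spherical priors at all temperatures," arXiv:2506.20768.

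[11] J. Liu and Z. Yu, "TAP accuracy below the fluctuation scale and universal posterior geometry in spherical linear models," arXiv:2609.20577.

[12] Z. Fan, S. Mei, and A. Montanari, "TAP free energy, spin glasses, and variational inference," arXiv:1808.07890.

[13] Y. Gordon, "Some inequalities for Gaussian processes and applications," *Israel J. Math.*, vol. 50, 1985.

[14] M. Stojnic, "Lifting/lowering Hopfield models ground state energies," arXiv preprint, 2013.

[15] E. Subag, "Free energy landscapes in spherical spin glasses," arXiv:1804.10576.

[16] W.-K. Chen, D. Panchenko, and E. Subag, "The generalized TAP free energy," arXiv:1812.05066.

[17] D. Belius, "High temperature TAP upper bound for the free energy of mean field spin glasses," arXiv:2204.00681.

[18] J. Boursier, "Large deviations for the maximum of the generalized TAP free energy," arXiv:2607.29330.

[19] A. Montanari, "Estimating random variables from random sparse observations," *Eur. Trans. Telecommun.*, vol. 19, 2008.

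[20] P. Raghavendra and N. Tan, "Approximating CSPs with global cardinality constraints using SDP hierarchies," *Proc. SODA*, 2012.

[21] S. B. Korada and A. Montanari, "Applications of the Lindeberg principle in communications and statistical learning," *IEEE Trans. Inform. Theory*, vol. 57, 2011.

[22] S. B. Korada and N. Macris, "Tight bounds on the capacity of binary input random CDMA systems," *IEEE Trans. Inform. Theory*, vol. 56, 2010.

[23] S. Som and P. Schniter, "Compressive imaging using approximate message passing and a Markov-tree prior," *IEEE Trans. Signal Process.*, vol. 60, 2012.

[24] D. L. Donoho, A. Javanmard, and A. Montanari, "Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing," arXiv:1112.0708.

[25] A. Guionnet, J. Ko, F. Krzakala, and L. Zdeborová, "Low-rank matrix estimation with inhomogeneous noise," arXiv:2208.05918.

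[26] D. Guo, S. Shamai, and S. Verdú, "Mutual information and minimum mean-square error in Gaussian channels," *IEEE Trans. Inform. Theory*, vol. 51, 2005.

[27] R. Vershynin, *High-Dimensional Probability*. Cambridge Univ. Press, 2018.

[28] A. Prékopa, "On logarithmic concave measures and functions," *Acta Sci. Math. (Szeged)*, vol. 34, 1973.

[29] A. Frieze and R. Kannan, "Quick approximation to matrices and applications," *Combinatorica*, vol. 19, 1999.
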